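\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R^+}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\ov}{\overline}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\exc}{exc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
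\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\renewcommand{\theconjecture}{\Alph{conjecture}}

\title[Reductions of crystalline representations of even weight]{On the reductions of certain higher-dimensional crystalline representations of even weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Breuil, Buzzard, and Emerton conjectured that a two-dimensional crystalline representation of $G_{\Q_p}$ of even weight and non-integral slope has irreducible reduction. We prove a version of this in every even dimension, in which the trace of Frobenius is replaced by a Hasse--Witt matrix. It holds for all odd primes and all even weights, with no bound on the slopes. It contains the conjecture, and it gives an analogue in parallel weight over every unramified extension of $\Q_p$.
\end{abstract}

\maketitle

\section{Introduction and results}

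\subsection{Background}
Throughout, $p$ is an odd prime, $v$ is the valuation on $\ov\Q_p$ with $v(p)=1$, and $k\ge2$ is an \emph{even} integer. For a $p$-adic Galois representation $V$, we write $\ov V$ for the semi-simplification over $\ov\F_p$ of the reduction of a stable lattice. For $v(a)>0$, let $V_{k,a}$ be the crystalline representation of $G_{\Q_p}$ with Hodge--Tate weights $(0,k-1)$ such that Frobenius on $D_{\rm cris}(V_{k,a}^*)$ has characteristic polynomial $X^2-aX+p^{k-1}$. The following is due to Breuil, Buzzard, and Emerton \cite[Conjecture 4.1.1]{BG16}.

\begin{conjecture}\label{conj}
If $v(a)\notin\Z$ then $\ov V_{k,a}$ is irreducible.
\end{conjecture}

Arsovski \cite{Ars1,Ars3} proved this for $v(a)<\frac{p-1}2$. Bhattacharya, Ghate, and Vangala \cite{BGV26} reached slopes below $p-2$ under conditions on $k$. For $p\ge11$, Liu, Truong, Xiao, and Zhao \cite{LTXZ2} excluded very generic reducible reductions at all non-integral slopes, by proving the ghost conjecture of Bergdall and Pollack \cite{BP19} in that case. Wang \cite{Wan26} has carried their theorem over to non-generic cases, such as the tr\`es ramifi\'e case for $p\ge11$.

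The passage to Galois representations in these works uses the $p$-adic Langlands correspondence, and so is confined to dimension two and to the base field $\Q_p$. Over unramified fields, reductions have been computed for parameters of large valuation and for small weights (see \cite{Dou10}, \cite{Guz24}).

\subsection{Results}
Let $m\ge1$, $A\in M_m(\ov\Z_p)$, and $C\in\GL_m(\ov\Z_p)$. Let $D_{k,A,C}$ be the filtered $\varphi$-module $\ov\Q_p^m\oplus\ov\Q_p^m$ with
\[
\varphi=\begin{pmatrix}0&-C\\p^{k-1}&A\end{pmatrix},
\]
whose filtration jumps at $0$ and $k-1$ and has the first summand as $\Fil^{k-1}$. The standard lattice is strongly divisible, so $D_{k,A,C}=D_{\rm cris}(V_{k,A,C}^*)$ for a crystalline representation $V_{k,A,C}$. The matrix $A$ is the Hasse--Witt matrix of the lattice, and it need not commute with $C$. Conversely, a crystalline representation with weights $0$ and $k-1$, each of multiplicity $m$, has this form if it has a strongly divisible lattice whose Hasse--Witt matrix reduces to zero: take $p^{1-k}\varphi(\Fil^{k-1})$ as the second summand.

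Let $a_1,\dots,a_m$ be the elementary divisors of $A$, and let $s_1\le\dots\le s_m\le\infty$ be their valuations. Our main result is the following.

\begin{theorem}\label{main}
Suppose that no $s_j$ is an integer. Suppose also that, whenever an integer lies between $s_j$ and $s_{j+1}$,
\begin{equation}\label{hyp}
v\bigl(\tr\textstyle\bigwedge^jA\bigr)=v\bigl(\tr\bigwedge^j(C^{-1}A)\bigr)=s_1+\dots+s_j .
\end{equation}
Then there are unramified characters $\chi_j$ such that
\[
\ov V_{k,A,C}\cong\textstyle\bigoplus_{j=1}^m\ov V_{k,a_j}\otimes\chi_j .
\]
Each $\ov V_{k,a_j}$ is irreducible and depends only on $k$ and $\lfloor s_j\rfloor$.
\end{theorem}

Condition \eqref{hyp} is empty if the $s_j$ all have the same integer part. In particular, the case $m=1$ is conjecture~\ref{conj}. In general, write $A=A_1\operatorname{diag}(a_j)A_2$ with $A_1,A_2\in\GL_m(\ov\Z_p)$. Then \eqref{hyp} asks that certain leading minors of $A_2A_1$ and $A_2C^{-1}A_1$ be units, which is a dense open condition on the reductions of $A_1,A_2,C$.

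\begin{corollary}\label{unr}
Let $F/\Q_p$ be unramified of degree $m$. Let $V$ be a two-dimensional crystalline representation of $G_F$ with all labelled weights equal to $(0,k-1)$. Suppose that $D_{\rm cris}(V^*)=\bigoplus_{j\in\Z/m}D_j$ has bases in which $\Fil^{k-1}D_j$ is the first coordinate line and $\varphi:D_j\to D_{j+1}$ is $\mat0{-c_j}{p^{k-1}}{a_j}$, with $c_j$ a unit. If there is an integer $\nu\ge1$ with $\nu-1<v(a_j)<\nu$ for all $j$, then $\ov V$ and $\ov V_{k,a_0}$ agree on inertia. Consequently $\ov V$ is irreducible if and only if $m$ is odd.
\end{corollary}

\begin{proof}
The induction of $V$ to $G_{\Q_p}$ is some $V_{k,A,C}$, where $A$ is a monomial matrix with entries $a_j$. By theorem~\ref{main}, its reduction is $(\chi\oplus\chi^p)^m$ on inertia, where $\chi\ne\chi^p$ are the inertial characters of $\ov V_{k,a_0}$. On inertia, $\det\ov V=\det\ov V_{k,a_0}=\chi^{p+1}$, so $\ov V$ restricts to $\chi\oplus\chi^p$. The Frobenius of $F$ exchanges these two characters exactly when $m$ is odd.
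\end{proof}

Condition \eqref{hyp} cannot be dropped. For $k=p+3$, $C=1$, and $A=\mat0{p^{1/2}}{p^{3/2}}0$ we get $V_{k,p}\oplus V_{k,-p}$, whose reduction is a sum of characters \cite[\S3.2]{Ber10}. Nor is it enough, in higher dimension, that the slopes of Frobenius be non-integral. Take $k-1=1+p+\dots+p^{p-1}$, and induce the $(k-1)$st power of a Lubin--Tate character from the unramified extension of degree $p$. All slopes are $(k-1)/p$, and the reduction is again a sum of characters. We prove nothing about non-parallel weights, or about the situation of corollary~\ref{unr} when the $v(a_j)$ have different integer parts.

The proof reduces the theorem to a statement about the Smith normal form of one operator at a vertex of the tree of $\GL_2(\Q_p)$. Unlike eigenvalues, a Smith normal form can be combined with the non-commuting matrices $A$ and $C$. Section~\ref{sec2} adapts the method of Berger and Breuil \cite{BB10,Ber10} to higher dimension. The polynomials of section~\ref{sec3} are the ghost coefficients of \cite{BP19}, in the local form of \cite{LTXZ1}. In generic cases, their duality, the description of their Newton polygons, and their relation to principal minors are due to \cite{LTXZ1,LTXZ2}; see also \cite{Wan26}. We prove what we need for all odd $p$. The main new steps are lemmas~\ref{hodge} and~\ref{rows}, which control all minors by a maximum principle, and their use in section~\ref{sec5}.

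\section{Computing $\ov V_{k,A,C}$ by computing $\ov\Theta_{k,A,C}$}\label{sec2}

Put $r=k-2$, and let $\mathbf a,\mathbf c$ be the transposes of $A,C$. We work over a sufficiently large finite extension $E\ni p^{1/2}$ of $\Q_p$, with integers $\cO$, uniformizer $\varpi$, and residue field $\F$. The unit ball of a normed space $Z$ is $Z^\circ$, and $\ov Z=Z^\circ/\varpi$. Let $K=\GL_2(\Z_p)$, let $\Iw$ be the subgroup of matrices that are upper triangular modulo $p$, and let $\Pi=\mat01p0$.

Let $W=W_r$ be the space of polynomials in $z$ of degree at most $r$, with the right action $P|\mat abc\delta=(cz+\delta)^rP\bigl(\frac{az+b}{cz+\delta}\bigr)$. Expanding $(axz+bx+cz+\delta)^r$ in two ways gives
\begin{equation}\label{transp}
\tbinom rj[z^i](az+b)^j(cz+\delta)^{r-j}=\tbinom ri[z^j](az+c)^i(bz+\delta)^{r-i}.
\end{equation}
For $\vartheta\in\{0,\frac12,1\}$, let $|\cdot|_\vartheta$ be the norm on $W$ for which the monomials are orthogonal and
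\[
|z^i|_\vartheta=p^{i/2-r/4}\,\bigl|\tbinom ri\bigr|^{-\vartheta}.
\]
In an orthonormal monomial basis, the pro-$p$ Sylow subgroup of $\Iw$ acts by matrices congruent to $1$. For $\vartheta=0$ this is clear, and for $\vartheta=1$ it follows from \eqref{transp}. It then holds for $\vartheta=\frac12$, since the valuation of each entry is affine in $\vartheta$. So $\Iw$ acts by isometries, and it preserves the grading of $\ov W$ by degree. The operator $p^{-r/2}\Pi$ is an isometry which exchanges degrees $i$ and $r-i$. Under the symmetric pairing $\langle z^i,z^j\rangle=[i+j=r](-1)^i\binom ri^{-1}$, the norms $|\cdot|_\vartheta$ and $|\cdot|_{1-\vartheta}$ are dual. This pairing is invariant up to $\det^r$.

We view the vertices of the tree as the balls $b=c+p^j\Z_p$. Each has a parent $b^+$ and $p$ children $b'$. Let $\GL_2(\Q_p)$ act on $W^*$ by $(g\ell)(P)=p^{-rv(\det g)/2}\ell(P|g)$. The dual of $|\cdot|_{1/2}$ is invariant under the stabilizer of the edge $\{\Z_p,p^{-1}\Z_p\}$, so its translates give a norm $|\cdot|_e$ on $W^*$ for every edge $e$.

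Let $\Theta_{k,A,C}$ be the compact $\cO$-module of functions $f$ from vertices to $W^*\otimes E^m$ such that $|f(b)|_e\le1$ for every edge $e$ at $b$, and
\begin{equation}\label{harm}
p^{r/2}\Bigl(\sum_{b'}f(b')+\mathbf cf(b^+)\Bigr)=\mathbf af(b).
\end{equation}
The group $\Aff=\mat{\Q_p^\times}{\Q_p}01$ acts on it. Put $\ov\Theta_{k,A,C}=\Theta_{k,A,C}/\varpi$.

We use the following facts about $(\varphi,\Gamma)$-modules of representations $\tau$ over $\F$, of any dimension (see \cite[\S\S II, III]{Col10} and \cite[\S1.2]{Ber10}).
\begin{itemize}
\item The functor $\tau\mapsto\varprojlim_\psi D^\sharp(\tau)$ to compact $\Aff$-modules is exact. For any $\psi$-stable lattice in $D(\tau)$, the inverse limit under $\psi$ has finite index in $\varprojlim_\psi D^\sharp(\tau)$.
\item If $\tau$ is irreducible, then $\Omega(\tau)=\varprojlim_\psi D^\natural(\tau)$ is infinite-dimensional and topologically irreducible, and it determines $\tau$.
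\end{itemize}

\begin{lemma}\label{tree}
Suppose that $s_1>0$. Then $\ov\Theta_{k,A,C}$ has finite length. Its infinite-dimensional factors, with multiplicities, are the $\Omega(\tau)$ for the factors $\tau$ of $\ov V_{k,A,C}$.
\end{lemma}

\begin{proof}
Let $D=D_{\rm cris}(V_{k,A,C})$, and let $\pr:D\to D/\Fil^0D=E^m$ be the projection. From the matrix of $\varphi$ we see that $(\pr,\pr\varphi^{-1}):D\to E^{2m}$ is bijective, that
\begin{equation}\label{CH}
\pr\varphi^{-2}=\mathbf a\pr\varphi^{-1}-p^{k-1}\mathbf c\pr,
\end{equation}
and that $p^{k-1}\varphi$ is topologically nilpotent on $D$.

Let $\mathbf N$ be the Wach module of a stable lattice, and let $\cR$ be the ring of analytic functions on the disc $|\pi|<1$. We recall from \cite[\S\S II, III]{Ber04} and \cite[\S\S2.2, 3.3]{KR09} that $\mathbf N$ is free over $\cO[[\pi]]$ and that
\[
\mathbf N\subset\varphi^*\mathbf N\subset(\varphi(\pi)/\pi)^{1-k}\mathbf N;
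\]
in particular $\psi(\mathbf N)\subset\mathbf N$. Moreover, $\cR\otimes\mathbf N$ is the set of $x\in\cR\otimes D$ such that, for all $l\ge1$, the function $\pr(1\otimes\varphi^{-l})x$ vanishes to order $k-1$ wherever $1+\pi$ is a primitive $p^l$th root of unity.

By the Amice transform, a sequence $(x_n)\in\varprojlim_\psi(\cR\otimes D)$ is the same as a $D$-valued distribution $\mu$ on $\Q_p$. Here $x_n=x_{0,-n}$, where
\[
x_{c,j}=(1\otimes\varphi^{-j})\int_{c+p^j\Z_p}(1+\pi)^{(z-c)/p^j}d\mu .
\]
For $l\ge0$ we have
\begin{equation}\label{split}
x_{c,j}=\sum_{0\le i<p^l}(1+\pi)^i\varphi^l(x_{c+ip^j,\,j+l}).
\end{equation}
For $b=c+p^j\Z_p$, let $\mu(b)\in W^*\otimes D$ be integration over $b$, and put $f_0(b)=\pr\varphi^{-j-1}\mu(b)$. A function on $\Z/p^l$ factors through $\Z/p^{l-1}$ if and only if its Fourier transform vanishes at the primitive characters. Hence all $x_n$ lie in $\cR\otimes\mathbf N$ if and only if
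\begin{equation}\label{child}
\pr\varphi^{-j-1}\mu(b')=p^{-1}f_0(b)\quad\text{for all $b$ and all children $b'$ of $b$.}
\end{equation}
Given any function $f_0$, its defining formula and \eqref{child} determine a family $\mu(b)$. By \eqref{CH}, this family is additive if and only if $f(b)=p^{-jr/2}f_0(b)$ satisfies \eqref{harm}. Also, $f$ is bounded if and only if the moments $\varphi^{-j}\mu(b)\bigl(((z-c)/p^j)^i\bigr)$ with $i\le r$ are bounded.

If all $x_n$ lie in $\mathbf N$ then so do all $x_{c,j}$, and therefore $f$ is uniformly bounded.

Conversely, let $f\in\Theta_{k,A,C}$. We use the argument of Amice--V\'elu and Vishik. To integrate an analytic function on $b$, use its Taylor polynomials of degree $r$ on the balls $l$ levels below $b$. After applying $\varphi^{-j}$, successive approximations differ by $O(\|(p^{k-1}\varphi)^l\|)$ times the Gauss norm of the function. So the $\mu(b)$ extend uniquely to a distribution for which the functionals $\varphi^{-j}\int_b$ are uniformly bounded for the Gauss norms.

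The $x_{c,j}$ then lie in $\cR\otimes\mathbf N$, and their coordinates in a basis of $\mathbf N$ are uniformly bounded on $|\pi|\le1/p$. By \eqref{split}, the coordinates of $(\varphi^l(\pi)/\pi)^{k-1}x_{c,j}$ obey the same bound on the circle $|\pi|=p^{-1/p^l}$. On that circle the Gauss norm of $\varphi^l(\pi)$ is $1/p$. Letting $l\to\infty$, we find that all $x_n$ lie in a fixed multiple of $\mathbf N$.

Thus $(x_n)\mapsto f$ is a continuous $\Aff$-equivariant injection of $\varprojlim_\psi\mathbf N$, with image commensurable with $\Theta_{k,A,C}$. By the Brauer--Nesbitt argument, $\ov\Theta_{k,A,C}$ has the same factors as $\varprojlim_\psi(\mathbf N/\varpi)$. The facts recalled above complete the proof.
\end{proof}

Lemma~\ref{tree} reduces theorem~\ref{main} to the following statement.

\begin{theorem}\label{main2}
For each $s\in(0,\infty]\setminus\Z$ there are a finite set $\mathcal I(s)$ and infinite-dimensional compact $\Aff$-modules $\Omega_i(s,c)$, for $i\in\mathcal I(s)$ and $c\in\F^\times$, which depend on $s$ only through $\lfloor s\rfloor$ and have the following property. Under the hypotheses of theorem~\ref{main}, $\ov\Theta_{k,A,C}$ has a filtration whose graded pieces are
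\[
\Omega_i(s_j,c_{ij})\qquad(1\le j\le m,\ i\in\mathcal I(s_j))
\]
for some $c_{ij}\in\F^\times$. If $m=1$ then each $c_{i1}$ is the reduction of $C$.
\end{theorem}

\begin{proof}[Proof that theorem~\ref{main2} implies theorem~\ref{main}]
The case $m=1$ shows that $\ov V_{k,a}$ depends only on $\lfloor v(a)\rfloor$ when $v(a)\notin\Z$. Now $V_{k,-a}$ is the twist of $V_{k,a}$ by the unramified quadratic character, so $\ov V_{k,a}$ is invariant under this twist. If it were reducible, its two characters would agree on inertia. Its determinant on inertia would then be an even power of the cyclotomic character, whereas $k-1$ is odd. So $\ov V_{k,a}$ is irreducible.

For a unit $c$, the representation $V_{k,a,c}$ is an unramified twist of $V_{k,a/\sqrt c}$. By lemma~\ref{tree}, $\mathcal I(s)$ therefore has one element $i$, and $\Omega_i(s,c)$ has one infinite-dimensional factor. This factor is $\Omega(\ov V_{k,a}\otimes\chi)$, with $v(a)=s$ and $\chi$ unramified. Now apply lemma~\ref{tree} for general $m$.
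\end{proof}

\section{Combinatorics}\label{sec3}

Fix an even integer $\alpha\in[0,p-1]$ and a class $\beta$ modulo $p-1$. In this section, congruences are modulo $p-1$. A \emph{weight} is an integer $\rho\equiv\alpha+2\beta$. A \emph{degree} is an integer congruent to $\beta$ or to $\alpha+\beta$. List the degrees in increasing order as $(d_j)_{j\in\Z}$, with $d_0<0\le d_1$. Consecutive degrees differ by an even number between $2$ and $p-1$. Put
\[
o(d,\rho)=\begin{cases}1&\text{if $\rho-(p+1)d\ge p$, or if $\rho-(p+1)d=\alpha$ and $d\equiv\beta$,}\\0&\text{otherwise.}\end{cases}
\]
This is non-increasing in the degree $d$. For $\alpha>0$ it is a step function of $\rho$, which becomes $1$ when $\rho-(p+1)d$ reaches $\alpha$ (if $d\equiv\beta$) or $2p-2-\alpha$ (if $d\equiv\alpha+\beta$). The function for $\alpha=0$ is obtained from the one for $\alpha=p-1$ by moving its first $1$ to the preceding weight.

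For a weight $\rho\ge0$, let $\iota=\iota(\rho)$ be the number of degrees in $[0,\rho]$, and let $u=u(\rho)=\sum_{j\ge1}o(d_j,\rho)$. Write $j^*=\iota+1-j$, so that $d_{j^*}=\rho-d_j$. Define
\[
g_n(w)=\prod_{\rho\ge0}\bigl(p(w-\rho)\bigr)^{\max\{0,\min\{n-u,\ \iota-u-n\}\}}\qquad(n\ge0).
\]
For $n\ge1$ and any weight $\rho$, the exponent of $p(w-\rho)$ in $g_n/g_{n-1}$ is
\begin{equation}\label{eps}
\sgn(\rho-2d_n)-o(d_n,\rho)+o(\rho-d_n,\rho).
\end{equation}
Call $n\ge1$ \emph{loose} if $\alpha<p-1$, $d_n\equiv\alpha+\beta$, and $(d_n,d_{n+1}]$ contains no multiple of $p$. Put $\ell_n=\sum_{j=1}^n(d_j-\lfloor d_j/p\rfloor)$.

\begin{lemma}\label{deg}
We have $\deg g_n=\ell_n+[n\text{ is loose}]$.
\end{lemma}

\begin{proof}
Write $d=d_n$. Summing \eqref{eps} over $\rho$ shows that $\deg g_n-\deg g_{n-1}$ equals
\[
\begin{cases}
d-\lfloor(d+\alpha+1)/p\rfloor=d-1-\lfloor d_{n-1}/p\rfloor&\text{if }0<\alpha<p-1,\ d\equiv\beta,\\
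d+1-\lceil(d-\alpha)/p\rceil=d+1-\lfloor d_{n+1}/p\rfloor&\text{if }0<\alpha<p-1,\ d\equiv\alpha+\beta,\\
d-\lfloor d/p\rfloor&\text{if }\alpha=p-1,\\
d-\lfloor d/p\rfloor+[p\mid d]-[p\mid d+1]&\text{if }\alpha=0.
\end{cases}
\]
In each case this is $d-\lfloor d/p\rfloor+[n\text{ is loose}]-[n-1\text{ is loose}]$.
\end{proof}

\begin{lemma}\label{values}
Let $i\ge0$ be an integer, and let $n$ be the number of degrees in $[0,i]$.
\begin{enumerate}
\item If $i$ is a weight then $v(g_n(i))=ni/2+u$. If moreover $2u\le n$, then $v(g_{n-u}(i))-v(g_u(i))=(n-2u)i/2$.
\item If $i$ is not a weight then $v(g_n(i))+v(g_n'(i))=n(i+1)$, where $g_n'$ is attached to the pair $(\alpha,i-\alpha-\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Primes will refer to the pair $(\alpha,i-\alpha-\beta)$, which is $(\alpha,\beta)$ if $i$ is a weight. Let $d=d_j\in[0,i]$, so that $d'=i-d$ is the primed degree of index $n+1-j$. Put
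\[
\eta(y)=\tfrac{1+\sgn y}2-o(d,i+y),\qquad\eta'(y)=\tfrac{1+\sgn y}2-o'(d',i+y),
\]
each on its own class modulo $p-1$. For $\alpha>0$, the values of $y$ at which the two step functions become $1$ add up to $(p-1)(i+2)$. Hence $\sum\eta+\sum\eta'=i+1$. The case $\alpha=0$ of this identity follows from the case $\alpha=p-1$.

Since $o(i+y-d,i+y)=o'(d',i-py)$, the exponent \eqref{eps} for $g_j/g_{j-1}$ at $\rho=i+y$ is
\[
\sgn(y+d'-d)-\sgn(y)+\eta(y)-\eta'(-py).
\]
The symmetric formula holds for $g'_{n+1-j}/g'_{n-j}$. The two exponents at $y=0$, if present, cancel. Multiply the others by $v(py)$ and add. The sign terms cancel under $y\mapsto-y$, and the remaining terms give $\sum_{y\ne0}\eta(y)+\sum_{y\ne0}\eta'(y)$.

So the product of the two quotients, evaluated at $i$, has valuation $i+1$ if $i$ is not a weight, and $i+o(d,i)+o(d',i)$ if it is. Summing over $j$ gives all three formulas.
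\end{proof}

Let $\rho\ge0$ be a weight, put $\rho_l=\rho+(p-1)l$, and let $j<j^*$. Define
\[
\cW=\{l\in\Z: o(d_j,\rho_l)=1,\ o(d_{j^*},\rho_l)=0\},\qquad\lambda=\lambda(j,\rho)=\max_{l\in\cW}v(l).
\]
The set $\cW$ grows as $j$ decreases. It contains $0$, so that $\lambda=\infty$, if $j\le0$ or if $\rho$ is large compared with $j$. Put $h=(d_{j^*}-d_j)/(p-1)$ and $\kappa(l)=\sgn(l+h)-\sgn(l-h)$. For real $L\ge0$, put $v_L(l)=\min\{L,v(l)\}$ and
\[
\gamma(L)=\gamma_{j,\rho}(L)=\sum_{l\in\cW}(1+2v_L(l))-\sum_l\kappa(l)(1+v_L(l)).
\]
Call an index $n$ \emph{tight} if $d=d_n$ satisfies one of the three conditions on the left below. Then $d_{n+1}=d+2$, and the set $\cW$ for $(n,2d+2)$ is shown on the right.
\[
\begin{array}{ll}
p\ge5,\ \alpha=p-3,\ d\equiv\alpha+\beta;\qquad&\{d+1,d+2\}\\
p=3,\ \alpha=2,\ 3\nmid d;&\{d,d+1,d+2,d+3\}\\
p=3,\ \alpha=0,\ 3\mid d;&\{d-1,d+1,d+2,d+4\}.
\end{array}
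\]
For a tight $n\ge1$, the corresponding $\lambda$ is $\lambda_n:=v((d+1)(d+2))$, and $\gamma(\lambda_n)=0$. A loose $n$ with $d_{n+1}=d_n+2$ is tight, with $\lambda_n=0$.

\begin{lemma}\label{gamma}
If $0<|l|\le h$ then $v(l)\le\lambda$. The function $\gamma$ is non-negative for $L\le\lambda$, and has slope $-2$ for $L\ge\lambda$. If $\gamma(L)=0$ for some $0<L\le\lambda$, then $j$ is tight and $j^*=j+1$.
\end{lemma}

\begin{proof}
Let $q=\lfloor h\rfloor$. For $\alpha>0$ the set $\cW$ is an interval. For $\alpha=0$ it is an interval whose two endpoints have been moved outwards by one. We compute
\[
\begin{array}{l|l|l}
&|\cW|&\gamma(0)\\\hline
0<\alpha<p-1,\ d_j\equiv\beta&(p+1)q+\alpha+2&(p-3)q+\alpha\\
0<\alpha<p-1,\ d_j\equiv\alpha+\beta&(p+1)q+p-1-\alpha&(p-3)q+p-3-\alpha\\
\alpha\in\{0,p-1\}&(p+1)q&(p-3)q.
\end{array}
\]
So $\gamma(0)\ge0$, and if $q\ge2$ then $\cW$ contains $3q$ consecutive integers.

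On $(i-1,i)$ the slope of $\gamma$ is $2|\cW\cap p^i\Z|-\sum_{p^i\mid l}\kappa(l)$. If $p^i\le h$, the first term is at least $6\lfloor q/p^i\rfloor$ and the second is at most $4\lfloor q/p^i\rfloor+2$. If $p^i>h$, the second term is $2$. The first two assertions follow.

Now let $\gamma(L)=0$ with $0<L\le\lambda$. Then $\gamma(0)$ and the first slope both vanish. For $p\ge5$, the table gives the claim. For $p=3$ and $q\ge2$, the first slope is at least $2q-\sum_{3\mid l}\kappa(l)>0$. So $q=1$, and $\cW$ contains exactly one multiple of $3$. This forces $\alpha=2$ and $3\nmid d_j$.
\end{proof}

A \emph{point} is a valuation $\zeta=\zeta_{c,L}$ on $\Q_p\langle w\rangle$, with $c\in\Z$ and $L\ge0$ real, given by
\[
v_\zeta\bigl(\textstyle\sum b_i(w-c)^i\bigr)=\min_i(v(b_i)+iL).
\]
We write $\zeta_0$ for the point with $L=0$. Put $\Gamma_n=v_\zeta(g_n)$ and $t_n=\Gamma_n-\Gamma_{n-1}$, and let $G_n=G_n(\zeta)$ be the lower convex hull of the sequence $\Gamma_n$. We count $0$ as a vertex of the hull. A \emph{bridge} is an interval $[n_1,n_2]$ of length at least $2$ such that $\Gamma=G$ at its ends and $\Gamma>G$ inside it.

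The lower bound $\Gamma_n\ge\deg g_n$ grows quadratically, and $g_n(c)\ne0$ for large $n$. So only finitely many $\Gamma_j$ affect $G_n(\zeta_{c,L})$ as $L$ varies. It follows that $G_n(\zeta_{c,L})$ is continuous in $L$. For large $L$ it equals the value $G_n(c)$ of the hull of the sequence $v(g_j(c))$.

\begin{lemma}\label{poly}
Let $\zeta$ be a point. For a weight $\rho\ge0$, write $L=v_\zeta(w-\rho)$.
\begin{enumerate}
\item Suppose that $L>\lambda(j,\rho)$ and $j\le n<j^*$. The height of $\Gamma_n$ above the chord of $\Gamma$ over $[j-1,j^*]$ depends on $\zeta$ only through $L$, and is an increasing affine function of $L$. For $n=j$ it is $-\gamma_{j,\rho}(L)/2$.
\item Every bridge has the form $[j-1,j^*]$, for some $\rho$ with $L>\lambda(j,\rho)$.
\item Let $n\ge1$ be tight and $\rho=2d_n+2$. If $L\ge\lambda_n$ and $t_{n+1}>t_n$, then $v_\zeta\bigl(\binom w{d_n+2}/\binom w{d_n}\bigr)>0$.
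\item Let $n\ge1$ be tight with $\lambda_n>0$, and let $\zeta=\zeta_{2d_n+2,\lambda_n}$. Then $t_i<t_n=t_{n+1}<t_{i'}$ whenever $1\le i<n$ and $i'>n+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $x=(w-\rho)/(p-1)$, and define the non-negative functions
\[
o_i(l)=o(d_i,\rho_l)-o(d_{i+1},\rho_l),\qquad\kappa_i(l)=\sgn(\rho_l-2d_i)-\sgn(\rho_l-2d_{i+1}).
\]
We have $o(\rho_l-d_i,\rho_l)=o(d_{i^*},\rho_{-pl})$. So \eqref{eps} gives, for $i\ge1$,
\begin{equation}\label{second}
t_{i+1}-t_i=\sum_l\bigl(o_i(l)-\kappa_i(l)\bigr)\bigl(1+v_\zeta(x-l)\bigr)+\sum_lo_{i^*-1}(l)\,v_\zeta(px+l).
\end{equation}
Both $v_\zeta(x-l)$ and $v_\zeta(px+l)$ are at least $v_L(l)$, with equality if $v(l)<L$.

Define $(t_i^L)_{i\in\Z}$, up to a constant, by replacing both of these valuations with $v_L(l)$ in \eqref{second}. We have $\kappa_{i^*-1}(l)=\kappa_i(-l)$. We also have $\sum_lo_i(l)=\sum_lo_{i^*-1}(l)$, because $d_i\equiv d_{i^*-1}$. So we can normalize the sequence by $t_i^L=-t_{i^*}^L$, and then
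\[
t_{i^*}^L=\gamma_{i,\rho}(L)/2\qquad(i<i^*).
\]

(1) By lemma~\ref{gamma}, the replacement changes nothing for $j\le i<j^*$. Thus $t_i-t_i^L$ is constant for $j\le i\le j^*$, and the height is $\sum_{i=j}^nt_i^L$. Each $\gamma_{i,\rho}$ involved has slope $-2$.

(2) Let $[n_1,n_2]$ be a bridge. Among the weights in $[2d_{n_1+1},2d_{n_2}]$, choose $\rho$ with $L$ maximal. Then $n_1<\iota/2<n_2$. By maximality, $v_\zeta(x-l)=v_L(l)$ whenever $\kappa_i(l)\ne0$ and $n_1<i<n_2$. Hence $t_i-t_i^L$ is non-decreasing for $n_1<i\le n_2$.

Let $Z$ be the largest interval $[j-1,j^*]$ with $L>\lambda(j,\rho)$. If there is none, let $Z=[\lfloor\iota/2\rfloor,\lceil\iota/2\rceil]$. By lemma~\ref{gamma}, $t_i^L$ is non-positive to the left of $Z$ and non-negative to the right. So we can subtract a linear function from $\Gamma$ to get a sequence $\Psi$ that is symmetric on $Z$ and that, within $[n_1,n_2]$, does not decrease as one moves away from $Z$.

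Assume that $\Psi_{n_2}\le\Psi_{n_1}$; the other case is symmetric. Then $\Psi>\Psi_{n_2}$ inside the bridge. This forces $n_2\in Z$, and then $\iota-n_2\le n_1$. Suppose that the last inequality is strict. Since $n_1$ lies on the hull, we get $\Psi_{\iota-n_1}=\Psi_{n_1}\le\Psi_{n_2}$, although $\iota-n_1$ is inside the bridge. So $n_1+n_2=\iota$ and $[n_1,n_2]\subset Z$.

(3) Write $d=d_n$. If $L>\lambda_n$ then $t_{n+1}-t_n=\gamma(L)<0$. So $L=\lambda_n$, and $v_\zeta(px+l)=v(l)$ on $\cW$. As $\gamma(\lambda_n)=0$, equation \eqref{second} gives some $l\in\cW$ with $v_\zeta(x-l)>v(l)$, and then $v(l)=\lambda_n$. From the list of the sets $\cW$, we may take $l\in\{d+1,d+2\}$. The claim follows from
\[
\tbinom w{d+2}\big/\tbinom wd=\prod_{l\in\{d+1,d+2\}}\frac{px-(x-l)}l.
\]

(4) Here $v_\zeta(x-l)=v_L(l)$ for all $l$, so $t_i-t_i^L$ is non-decreasing for all $i\ge1$. Also $t_{n+1}-t_n=\gamma_{n,\rho}(\lambda_n)=0$. For $i<n$, lemma~\ref{gamma} gives $\gamma_{i,\rho}(\lambda_n)>0$.
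\end{proof}

\section{Computing the elementary divisors}\label{sec4}

The \emph{slopes} of a map $S$ between finite-dimensional normed spaces will mean the valuations of its elementary divisors in orthonormal bases. The sum of the first $n$ slopes is the least valuation of an $n\times n$ minor. Suppose that $s$ is not a finite slope. Put $S$ in Smith normal form, and let $N(S,s)$ be the span of the reductions of the target basis vectors that belong to slopes less than $s$. For $s\in v(E^\times)$, this is the reduction of the set of integral vectors in $p^{-s}S(\text{unit ball})$. If it has dimension $n$, then a suitable multiple of $\bigwedge^nS$ reduces to a map of rank one, with image $\bigwedge^nN(S,s)$.

Let $X=\Ind_\Iw^KW$. It is a sum of copies of $W$ indexed by the $p+1$ edges at the vertex $\Z_p$, and each $|\cdot|_\vartheta$ induces a $K$-invariant norm on it. Let $J:X\to X$ replace every component with the sum of all components. We study $J$ one Serre weight at a time, letting $r$ vary.

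Let $\sigma=\Sym^\alpha\otimes\det^\beta$, and let $\mathcal P$ be its projective envelope as a right $\Z_p[[K]]$-module. The functor $Z[\sigma]=\Hom_K^{\rm cont}(\mathcal P,Z)$ is exact. On modules of finite length it measures the multiplicity of $\sigma$.

The multiplicity of $\sigma$ in $\Sym^\rho\F^2$ is $u(\rho)$. To see this, filter by the powers of $\theta=x^py-xy^p$. The $d$th graded piece is a principal series if $\rho-(p+1)d\ge p$, and otherwise it is $\Sym^{\rho-(p+1)d}\otimes\det^d$. It contains $\sigma$ only if $d$ is a degree, and then with multiplicity $o(d,\rho)$.

Put $\chi_w(y)=\omega(y)^{\alpha+2\beta}(y/\omega(y))^w$, where $\omega$ is the Teichm\"uller character. Integral matrices $\mat abc\delta$ with $p\mid c$ and $p\nmid\delta$ act on $\mathcal A=\Q_p\langle w,z\rangle$ by $P\mapsto\chi_w(cz+\delta)P\bigl(\frac{az+b}{cz+\delta}\bigr)$. For $\phi\in\Hom_\Iw(\mathcal P,\mathcal A)$, put
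\[
(U\phi)(y)=\sum_{g\in(K\smallsetminus\Iw)/\Iw}\phi(yg)\,|\,g^{-1}\Pi .
\]
This map is equivariant for the $\Pi$-conjugate of the action of $\Iw$ on $\mathcal A$.

By Frobenius reciprocity, $\mathcal P|_\Iw$ is the sum of the projective envelopes of the characters whose induction contains $\sigma$, each taken once. These are the characters by which the finite diagonal torus acts on the $z^{d_j}$, and $\Pi$ permutes them. Let $y_0$ be the sum of torus eigenvectors generating these summands. Evaluation at $y_0$ identifies both the source and the target of $U$ with the closed span of the $z^{d_j}$, $j\ge1$. As $y_0$ generates $\mathcal P$ over $\Z_p[[\Iw]]$, the operator $U$ becomes the action of a $\Z_p$-valued measure, independent of $w$, on the set of matrices with
\begin{equation}\label{monoid}
p\mid a,\qquad p\mid c,\qquad p\nmid\delta.
\end{equation}

If $w=r$ is a weight, then $U$ preserves the span of $z^{d_1},\dots,z^{d_\iota}$. This span is $X[\sigma]$, isometrically for each $\vartheta$, and on it
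\begin{equation}\label{UJ}
U=\Pi J-\Pi.
\end{equation}
Here $J$ has rank $u$, and $\Pi$ is antidiagonal. The same holds with any weight $\rho\ge0$ in place of $r$.

Let $M$ be the matrix of $U$ in the basis $p^{d_j/2}\binom w{d_j}z^{d_j}$, and let $\Delta_n$ be its leading $n\times n$ minor. Rescaling the basis vectors does not change $\Delta_n$.

\begin{lemma}\label{classical}
The entries of $M$ lie in $\Q_p\langle w\rangle$, and $g_n$ divides $\Delta_n$ in that ring. For a weight $\rho\ge0$, the matrix $M(\rho)$ agrees with the matrix of $\Pi J$, extended by zeros, up to entries of valuation at least $\rho/2$.
\end{lemma}

\begin{proof}
After division by $\delta^r$, equation \eqref{transp} is a polynomial identity in $r$. So $M_{ij}$ is the integral over \eqref{monoid} of
\[
p^{(d_j-d_i)/2}\chi_w(\delta)\,\delta^{-d_i}\,[z^{d_j}]\,(az+c)^{d_i}(1+bz/\delta)^{w-d_i}.
\]
All degrees have the same parity, so this lies in $\Q_p\langle w\rangle$. At an integer $w$, it has valuation at least $(d_i+d_j)/2$. Together with \eqref{UJ}, this proves the last assertion.

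For $n\le\iota$, the leading $n\times n$ block of $\Pi J-\Pi$ has rank at most $u+\max\{0,2n-\iota\}$. The order of vanishing of $\Delta_n$ at $\rho$ is at least the corank of this block, so $g_n\mid\Delta_n$.
\end{proof}

Write $[n]=\{1,\dots,n\}$ and $[n]'=[n-1]\cup\{n+1\}$.

\begin{lemma}\label{gauss}
The quotient $\Delta_n/g_n$ is a unit of $\Z_p\langle w\rangle$. Every $n\times n$ minor $Q$ of $M$ satisfies $v_{\zeta_0}(Q)\ge\deg g_n$. If equality holds and $Q$ has row set $R\ne[n]$, then $n$ is tight, $\lambda_n=0$, and $R=[n]'$.
\end{lemma}

\begin{proof}
Let $\mathfrak n$ be the maximal ideal of $\Z_p[[e^{pw}-1]]$. Division by $p^i$, followed by reduction, embeds $\mathfrak n^i/\mathfrak n^{i+1}$ in the polynomials of degree at most $i$ in $\F_p[w]$.

We use \cite[Proposition 3.14]{LWX17}: for a matrix as in \eqref{monoid}, the coefficient of $\binom zi$ in the image of $\binom zj$ lies in $\mathfrak n^{\max\{0,\,i-\lfloor j/p\rfloor\}}$. Replace each $\binom zd$ with the sum of its terms whose exponent is congruent to $d$ modulo $p-1$. This is the projection to a torus eigenspace, hence an integral upper unitriangular change of basis, and it preserves the estimate. We obtain a matrix $B$ for $U$ with $B_{ij}\in\mathfrak n^{\max\{0,\,d_i-\lfloor d_j/p\rfloor\}}$.

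In the basis $z^{d_j}/d_j!$ the matrix of $U$ is $YBY^{-1}$, where $Y$ is upper unitriangular and $Y_{ij}$ is either $0$ or $[T^{d_j}]\log(1+T)^{d_i}$. Thus $v(Y_{ij})\ge-(d_j-d_i)/2$. Scale the $j$th vector of both bases by $p^{d_j/2}$, obtaining $\tilde Y$ and $\tilde B$. Then $\tilde Y$ is integral. Moreover, $M$ is conjugate to $\tilde Y\tilde B\tilde Y^{-1}$ by a diagonal matrix whose entries have valuation $0$ at $\zeta_0$.

Put $\exc(R)=\sum_{i\in R}d_i-\sum_{i\le n}d_i$ and $b_j=d_j/2-\lfloor d_j/p\rfloor$. The $b_j$ are non-decreasing, and $b_{n+1}\ge b_n+1$ if $n$ is loose. The minor of $\tilde B$ with rows $R'$ and columns $S'$ has valuation at $\zeta_0$ at least
\begin{equation}\label{halo}
\ell_n+\tfrac12\exc(R')+\Bigl(\sum_{j\in S'}b_j-\sum_{j\le n}b_j\Bigr).
\end{equation}
By the Cauchy--Binet formula, $Q$ is, up to a factor of valuation $0$, a convergent integral combination of such minors with $\exc(R')\ge\exc(R)$.

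Next, $\Delta_n=\sum_{R'}Y_{[n],R'}B_{R',[n]}$, with $B_{R',[n]}\in\mathfrak n^{\ell_n+\exc(R')}$ and $v(Y_{[n],R'})\ge-\frac12\exc(R')$. So $p^{-\ell_n}\Delta_n$ is integral, and its reduction is that of $p^{-\ell_n}B_{[n],[n]}$. This reduction has degree at most $\ell_n$.

Suppose that $n$ is loose. The reduction is divisible by a polynomial of degree $\deg g_n=\ell_n+1$, so it vanishes, and $B_{[n],[n]}\in\mathfrak n^{\ell_n+1}$. A term with $\exc(R')=2$ has $R'=[n]'$. Its coefficient $Y_{n,n+1}$ lies in $(d_n!/d_{n+1}!)\Z$, and so is $p$-integral. All further terms are divisible by $p^{\ell_n+2}$.

In every case, then, $p^{-\deg g_n}\Delta_n$ is integral, with reduction of degree at most $\deg g_n$. So $\Delta_n/g_n$ lies in $\Z_p\langle w\rangle$ and has constant reduction. The assertions about $Q$ follow from \eqref{halo}, from lemma~\ref{deg}, and from the bound just obtained for $B_{[n],[n]}$.

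It remains to show that the constant is non-zero. Evaluate at $i=d_n$. If $i$ is a weight, then $J-1$ has the eigenvalue $p$ with multiplicity $u$, and its other eigenvalues are $-1$. So $v(\Delta_n(i))=ni/2+u$, and lemma~\ref{values}(1) applies.

Otherwise, put $\varepsilon=\omega^{\alpha+2\beta-i}\ne1$. On polynomials of degree at most $i$ we have $U=\Pi\circ(1_{W_i}\otimes\mathcal S)[\sigma]$, where $\mathcal S:\Ind(1\otimes\varepsilon)\to\Ind(\varepsilon\otimes1)$ is the standard intertwiner for $\GL_2(\F_p)$. The pair $(\alpha,i-\alpha-\beta)$ gives, after a twist by $\varepsilon\circ\det$, the same $\sigma$ and the intertwiner in the opposite direction. The two intertwiners compose to $\pm p$. The two operators $\Pi$ contribute $\sum_{j\le n}d_j+\sum_{j\le n}(i-d_j)=ni$ to the valuations of the determinants. Hence $v(\Delta_n(i))+v(\Delta_n'(i))=n(i+1)$, and lemma~\ref{values}(2) applies.
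\end{proof}

The next two proofs use the following observation. Let $Q\ne0$ be an $n\times n$ minor of $M$, and put $\xi(\zeta)=\Gamma_n(\zeta)-v_\zeta(Q)$. The slope of $L\mapsto\xi(\zeta_{c,L})$ is the number of poles minus the number of zeros of $Q/g_n$ in the corresponding disc.

Given $\zeta=\zeta_{c,L_1}$, let $L_0\ge0$ be minimal such that $\xi(\zeta_{c,L})$ is non-increasing on $[L_0,L_1]$. If $L_0>0$, the closed disc $v(w-c)\ge L_0$ contains more poles than zeros. So does one of its residue discs, and we may continue in this way. We find a root $\rho$ of $g_n$ such that
\begin{equation}\label{path}
\zeta_{\rho,L_0}=\zeta_{c,L_0},\quad\text{and}\quad L\mapsto\xi(\zeta_{\rho,L})\text{ has slope at least $1$ on }[L_0,\infty).
\end{equation}

\begin{lemma}\label{hodge}
For every point $\zeta$, the infimum $H_n(\zeta)$ of $v_\zeta(Q)$ over the $n\times n$ minors $Q$ of $M$ equals $G_n(\zeta)$.
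\end{lemma}

\begin{proof}
The sequence $H_n$ is finite by lemma~\ref{gauss}. It is convex, being the limit of the corresponding sequences for finite truncations of $M$. Also $H_n\le v_\zeta(\Delta_n)=\Gamma_n$. So $H\le G$. We prove the reverse inequality by induction on $n$, for all points at once.

If $n-1$ is not a vertex at $\zeta$, then $H_n\ge2H_{n-1}-H_{n-2}=G_n$. If it is a vertex, then parts (1) and (2) of lemma~\ref{poly} show that $\Gamma_n-G_n$ equals
\[
\epsilon(\zeta):=\max\bigl\{0,\ \max_\rho\,(v_\zeta(w-\rho)-L_\rho)\bigr\}.
\]
Here $\rho$ runs over the finitely many weights with $n<n^*$ and $\lambda=\lambda(n,\rho)<\infty$, and $L_\rho=\lambda+\gamma_{n,\rho}(\lambda)/2\ge\lambda$. The function $\epsilon$ is defined at all points. Along any ray $\zeta_{c,L}$, its slopes lie between $0$ and $1$.

Suppose that $v_\zeta(Q)<G_n(\zeta)$. Then $n-1$ is a vertex at $\zeta$, and $\xi(\zeta)>\epsilon(\zeta)\ge0$. By lemma~\ref{gauss}, $\xi(\zeta_0)\le0$, so $L_0>0$. Travel from $\zeta$ to $\zeta_{c,L_0}$, and then along the ray \eqref{path}. On this path $\xi-\epsilon$ never decreases. The continuous function $G_n-v(Q)$ equals $\xi-\epsilon$ wherever it is positive, since $n-1$ must be a vertex there. Hence it never drops below its initial value, and $n-1$ is a vertex along the whole path.

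Let $L\to\infty$. We get $v(Q(\rho))<G_n(\rho)$ and $v(g_{n-1}(\rho))=G_{n-1}(\rho)<\infty$. Since $g_n(\rho)=0$, this means that $n-1=u(\rho)$. By lemma~\ref{classical}, the $n$th slope of every truncation of $M(\rho)$ is at least $\rho/2$. The induction hypothesis now gives
\[
v(Q(\rho))\ge G_u(\rho)+\rho/2=v(g_u(\rho))+\rho/2.
\]
By lemma~\ref{values}(1), the right side is the value at $n$ of the chord over $[u,\iota-u]$. So it is at least $G_n(\rho)$, which is a contradiction.
\end{proof}

\begin{lemma}\label{rows}
Let $n\ge1$ be a vertex at $\zeta$. Let $Q$ be an $n\times n$ minor of $M$ with row set $R\ne[n]$ and $v_\zeta(Q)=\Gamma_n$. Then $n$ is tight, $R=[n]'$, and $v_\zeta\bigl(\binom w{d_n+2}/\binom w{d_n}\bigr)>0$.
\end{lemma}

\begin{proof}
We have $\xi(\zeta)=0$. Put $\zeta'=\zeta_{c,L_0}$, so that $\xi(\zeta')\ge0$. We first show that
\begin{equation}\label{step}
n\text{ is tight},\qquad v_\zeta(w-2d_n-2)\ge\lambda_n,\qquad\zeta'=\zeta_{2d_n+2,\lambda_n}.
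\end{equation}
If $L_0=0$, this follows from lemma~\ref{gauss}, and so does $R=[n]'$.

Let $L_0>0$. For $L>L_0$ we have $\xi>0$ on the ray \eqref{path}. By lemma~\ref{hodge}, $n$ lies inside a bridge at those points. Lemma~\ref{poly}(2) leaves only finitely many possibilities for this bridge. So there is one pair $(j,\rho')$ that describes it for a sequence of values of $L$ decreasing to $L_0$. Put $\lambda=\lambda(j,\rho')$ and $L'=v_{\zeta'}(w-\rho')$. In the limit, $L'\ge\lambda$, and the affine functions of lemma~\ref{poly}(1) are non-negative at $L'$.

Now $v_\zeta(w-\rho')\ge L'$. If this valuation were greater than $\lambda$, then at $\zeta$ the index $n$ would lie on or above the chord over $[j-1,j^*]$, and would not be a vertex. Hence $v_\zeta(w-\rho')=L'=\lambda$, and $\gamma_{j,\rho'}(\lambda)\le0$. The valuation of $w-\rho'$ exceeds $L'$ at points of the ray arbitrarily close to $\zeta'$, so $L'=L_0>0$. By lemma~\ref{gamma}, $j$ is tight and $j^*=j+1$. Thus $j=n$, and \eqref{step} holds.

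Still assuming $L_0=\lambda_n>0$, we determine $R$. By lemma~\ref{poly}(4), at $\zeta'$ the indices $n\pm1$ are vertices and $n$ lies on the hull. The first two conditions in \eqref{step} cannot both hold for $n\pm1$ at $\zeta'$. Indeed, for $p\ge5$ these indices are not tight. For $p=3$ we have $\alpha=2$, so every tight index has positive $\lambda$, while $v_{\zeta'}(w-2d_{n\pm1}-2)=0$.

So at $\zeta'$ all minors of size $n\pm1$ and least valuation have row set $[n\pm1]$. Put a large finite truncation of $M$ in Smith normal form over the valuation ring of $\zeta'$. The first $n-1$ and the first $n+1$ target vectors then reduce to bases of the corresponding initial coordinate subspaces. Since $Q$ has least valuation at $\zeta'$, it follows that $[n-1]\subset R\subset[n+1]$. So $R=[n]'$.

The last assertion follows from \eqref{step} and lemma~\ref{poly}(3).
\end{proof}

\section{Proof of theorem~\ref{main2}}\label{sec5}

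We deduce the theorem from three propositions, which we prove afterwards. Unless stated otherwise, $X$ carries the self-dual norm, with $\vartheta=\frac12$. Then $\ov X=\bigoplus_{i=0}^r\ov X_i$, where $\ov X_i$ is induced from the line of degree $i$ in $\ov W$. Each $\ov X_i$ is a principal series, of length two, and the pairing makes it dual to $\ov X_{r-i}$. Put $\cJ=p^{r/2}J$; this operator is self-adjoint.

\begin{proposition}\label{P1}
The finite slopes of $\cJ$ are integers.
\end{proposition}

\begin{proposition}\label{P2}
If $s\notin\Z$, then $N(\cJ,s)=\bigoplus_iN_i(s)$ for $K$-stable subspaces $N_i(s)\subset\ov X_i$.
\end{proposition}

We identify $W^*$ with $W$ by the pairing, and translate these objects to every vertex $b$. For an edge $e$ at $b$, the reduction of $(W^*,|\cdot|_e)$ has a line of degree $i$. Seen from the other end of $e$, the same line has degree $r-i$.

\begin{proposition}\label{P3}
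Let $N$ be a non-zero proper $K$-stable subspace of $\ov X_i$, and let $c\in\F^\times$. Consider the families $y$ that assign to each oriented edge a vector in the line that has degree $i$ at its origin. Let $y_b\in\ov X_i$ collect the values on the edges leaving $b$. Let $x_b\in\ov X_{r-i}$ collect the values on the edges entering $b$, with the value coming from $b^+$ multiplied by $c$. Then the map
\[
y\longmapsto(y_b\bmod N,\ x_b\bmod N^\perp)_b
\]
is surjective, and its kernel $\Omega(N,c)$ is infinite-dimensional.
\end{proposition}

\begin{proof}[Proof that propositions~\ref{P1}--\ref{P3} imply theorem~\ref{main2}]
Let $\mathcal I(s)$ be the set of $i$ with $0\ne N_i(s)\ne\ov X_i$, and put $\Omega_i(s,c)=\Omega(N_i(s),c)$. By proposition~\ref{P1}, these depend only on $\lfloor s\rfloor$.

Given a function $f$ on vertices, put the value $f(b)$ on every oriented edge leaving $b$. For any family of values on oriented edges, define $x_b,y_b\in X\otimes E^m$ as in proposition~\ref{P3}, with $\mathbf c$ in place of $c$. The family comes from a solution of \eqref{harm} if and only if every $(x_b,y_b)$ lies in
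\[
\cG=\{(x,y): y\in\operatorname{im}(J)\otimes E^m,\ (1\otimes\mathbf a)y=(\cJ\otimes1)x\}.
\]
So $\Theta_{k,A,C}$ is the kernel of an $\Aff$-equivariant map of compact torsion-free modules
\[
\Phi:\prod_{e\text{ oriented}}(W^*\otimes E^m,|\cdot|_e)^\circ\longrightarrow\prod_b\bigl((X\otimes E^m)^{\oplus2}\bigr)^\circ/\cG^\circ .
\]
If its reduction $\ov\Phi$ is surjective, then so is $\Phi$, and $\ov\Theta_{k,A,C}=\ker\ov\Phi$.

Choose bases $(e_j)$ and $(e_j')$ of $\cO^m$ with $\mathbf ae_j=a_je_j'$. Choose orthonormal bases $(\mathsf x_l)$ and $(\mathsf y_l)$ of $X$ with $\cJ\mathsf x_l=q_l\mathsf y_l$. Then $\cG$ has an orthogonal basis consisting of the vectors
\[
(a_j\,\mathsf x_l\otimes e_j',\ q_l\,\mathsf y_l\otimes e_j)\quad(q_l\ne0),\qquad(\mathsf x_l\otimes e_j',\ 0)\quad(q_l=0).
\]
By proposition~\ref{P1}, $v(q_l)\ne s_j$ when $q_l\ne0$. By self-adjointness, the $\mathsf x_l$ with $v(q_l)\ge s_j$ reduce to a basis of $N(\cJ,s_j)^\perp$. Therefore
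\[
\ov\cG=\Bigl(\bigoplus_jN(\cJ,s_j)^\perp\otimes e_j'\Bigr)\oplus\Bigl(\bigoplus_jN(\cJ,s_j)\otimes e_j\Bigr).
\]
By proposition~\ref{P2}, $\ov\Phi$ is a direct sum of maps $\ov\Phi_i$, where $\ov\Phi_i$ involves the values that have degree $i$ at their origin.

Fix $i$. There are $m'\le m''$ such that $N_i(s_j)=0$ for $j\le m'$, and $N_i(s_j)=\ov X_i$ for $j>m''$, while for $m'<j\le m''$ it is one and the same non-zero proper subspace $N$. Put
\[
\cF^j=\langle e_{j+1},\dots,e_m\rangle,\qquad\cF_j=\langle e_1',\dots,e_j'\rangle\qquad\text{in }\F^m.
\]
The map $\ov\Phi_i$ records $y_b$ modulo $N\otimes\cF^{m'}+\ov X_i\otimes\cF^{m''}$, and $x_b$ modulo $N^\perp\otimes\cF_{m''}+\ov X_{r-i}\otimes\cF_{m'}$. (If $m'=m''$, the choice of $N$ is irrelevant.)

If $j\in\{m',m''\}$ and $0<j<m$, then a slope of $\cJ$, and so an integer, lies between $s_j$ and $s_{j+1}$. Condition \eqref{hyp} says that two maps of rank one on $\bigwedge^j\F^m$ have non-zero trace. This means that
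\begin{equation}\label{opp}
\F^m=\cF^j\oplus\cF_j=\cF^j\oplus\mathbf c^{-1}\cF_j\qquad(j=m',m'').
\end{equation}

Let $\mathbf c_e$ be $\mathbf c$ if the oriented edge $e$ points to a child, and $1$ otherwise. Compose $\ov\Phi_i$ with reduction modulo $\ov X_i\otimes\cF^{m'}$ and $\ov X_{r-i}\otimes\cF_{m''}$. The result is the product over $e$ of the maps
\[
(1,\mathbf c_e):\F^m\to\F^m/\cF^{m'}\oplus\F^m/\cF_{m''},
\]
each tensored with a line. By \eqref{opp}, each of these is surjective, and its kernel maps isomorphically onto both $\cF^{m'}/\cF^{m''}$ and $\cF_{m''}/\cF_{m'}$. Use the edges with $\mathbf c_e=1$ to identify these two quotients. The other edges then give an automorphism $\mathbf c'$ of $\cF^{m'}/\cF^{m''}$.

By the snake lemma, $\ov\Phi_i$ has the same kernel and cokernel as the map of proposition~\ref{P3}, taken with coefficients in $\cF^{m'}/\cF^{m''}$ and with $\mathbf c'$ in place of $c$. Put $\mathbf c'$ in triangular form. Proposition~\ref{P3} shows that $\ov\Phi_i$ is surjective. It also shows that the kernel is filtered by the $\Omega(N,c)$, where $c$ runs over the $m''-m'$ eigenvalues of $\mathbf c'$. If $m=1$ then $\mathbf c'$ is the reduction of $C$.
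\end{proof}

\begin{proof}[Proof of proposition~\ref{P1}]
If $r=0$, the only finite slope is $0$. Let $r>0$, and first take $\vartheta=0$. The edges at $\Z_p$ correspond to the points of $\mathbb P^1(\F_p)$. The reduction of a primitive integral form of degree $r$ vanishes to order at most $r/(p+1)$ at one of these points. At the corresponding edge, the form has norm at least $p^{r/4-r/(2p+2)}>1$. On the other hand, every monomial has norm at most $1$ at the edge for $0$ or at the edge for $\infty$. Hence $X^\circ\cap JX\subset\varpi JX^\circ$, and the finite slopes of $\cJ$ are less than $r/2$.

The Serre weights in $\ov X$ have $\alpha+2\beta\equiv r\bmod p-1$. So $\alpha$ is even, and section~\ref{sec4} applies to each of them. The multiplicities of $\sigma$ in the finite modules $(\cJ X^\circ+\varpi^jX^\circ)/\varpi^jX^\circ$, for $j\in\Z$, determine the slopes of $\cJ[\sigma]$. In particular, the slopes of $\cJ$ are those of the $\cJ[\sigma]$, each repeated $\dim\sigma$ times. The modules for $\vartheta=0$ and $\vartheta=1$ are dual up to a twist by $\det^r$, and $\sigma^\vee\otimes\det^r\cong\sigma$. So $\cJ[\sigma]$ has the same $u=u(r)$ finite slopes for these two norms, and all of them are less than $r/2$.

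Recall that $p^{-r/2}\Pi$ is an isometry. By \eqref{UJ}, the operators $\cJ$ and $U$ on $X[\sigma]$ have the same slopes below $r/2$, for each $\vartheta$. For $\vartheta=1$, lemma~\ref{classical} shows that these are also the slopes of $M(r)$ below $r/2$. By lemma~\ref{hodge}, applied to $\zeta_{r,L}$ with $L$ large, every $n\times n$ minor of $M(r)$ has valuation at least $G_n(r)$. The minor $\Delta_n(r)$ attains this bound at the vertices. So the slopes in question are the first $u$ slopes of $G(r)$, and $u$ is a vertex. They are integers, because $M(r)$ has entries in $\Q_p$.

Finally, the valuation of a minor of $U$ for $\vartheta=\frac12$ is the average of its valuations for $\vartheta=0$ and $\vartheta=1$. For minors of size $n\le u$ it is therefore at least $G_n(r)$, with equality for $\Delta_n(r)$ at the vertices. By convexity, the first $u$ slopes are the same for $\vartheta=\frac12$.
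\end{proof}

\begin{proof}[Proof of proposition~\ref{P2}]
There is nothing to prove if $r=0$. Otherwise, by the previous proof, we may assume that $s\in\frac12+\Z$ and $s<r/2$. By exactness, it suffices to show for each $\sigma$ that $N(\cJ[\sigma],s)$ is spanned by monomials. Equivalently, by \eqref{UJ}, we must show this for $N(U,s)$. Let $n$ be the dimension of this space. Then $n\le u$, and $n$ is a vertex of $G(r)$.

Suppose that $N(U,s)$ is not spanned by the first $n$ basis vectors. The reduction of $\bigwedge^nU$ has rank one, and $\Delta_n(r)$ has least valuation. So there is a minor, with column set $[n]$ and row set $R\ne[n]$, whose valuation for $\vartheta=\frac12$ is $G_n(r)$. Its valuations for $\vartheta=0$ and $\vartheta=1$ are at least $G_n(r)$, and their average is $G_n(r)$. Hence both equal $G_n(r)$.

Apply lemma~\ref{rows} at $\zeta_{r,L}$ with $L$ large. It gives $R=[n]'$, and it shows that $\binom r{d_{n+1}}/\binom r{d_n}$ is not a unit. But this number is the ratio of the minors for $\vartheta=0$ and $\vartheta=1$. This is a contradiction.
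\end{proof}

\begin{proof}[Proof of proposition~\ref{P3}]
Both $N$ and $N^\perp$ are non-zero and $K$-stable, so each of them projects onto every coordinate line. Prescribe an element of the target, fix a root of the tree, and solve for $y$ outwards from the root. On reaching a new vertex $b$, exactly one coordinate of $y_b$ and one coordinate of $x_b$ have been chosen, namely those on the edge towards the root. We can therefore complete $y_b$ and $x_b$ within their prescribed cosets. The possible choices at $b$ form an affine space of dimension
\[
(\dim N-1)+(\dim N^\perp-1)=p-1>0.
\]
This proves both assertions.
\end{proof}

\begin{thebibliography}{LTXZ23}

\bibitem[Ars21a]{Ars1} B. Arsovski, \emph{On the reductions of certain two-dimensional crystalline representations}, Doc. Math. 26 (2021).

\bibitem[Ars21b]{Ars3} B. Arsovski, \emph{On the reductions of certain two-dimensional crystalline representations, III}, arXiv:2102.13568.

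\bibitem[BB10]{BB10} L. Berger and C. Breuil, \emph{Sur quelques repr\'esentations potentiellement cristallines de $\GL_2(\Q_p)$}, Ast\'erisque 330 (2010).

\bibitem[Ber04]{Ber04} L. Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. 140 (2004), 1473--1498.

\bibitem[Ber10]{Ber10} L. Berger, \emph{Repr\'esentations modulaires de $\GL_2(\Q_p)$ et repr\'esentations galoisiennes de dimension $2$}, Ast\'erisque 330 (2010), 263--279.

\bibitem[BG16]{BG16} K. Buzzard and T. Gee, \emph{Slopes of modular forms}, in: Families of automorphic forms and the trace formula, Springer, 2016; arXiv:1502.02518.

\bibitem[BGV26]{BGV26} S. Bhattacharya, E. Ghate, and R. Vangala, \emph{Reductions of crystalline representations of fractional slope $<p-1$}, arXiv:2607.00930.

\bibitem[BP19]{BP19} J. Bergdall and R. Pollack, \emph{Slopes of modular forms and the ghost conjecture}, Int. Math. Res. Not. (2019).

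\bibitem[Col10]{Col10} P. Colmez, \emph{$(\varphi,\Gamma)$-modules et repr\'esentations du mirabolique de $\GL_2(\Q_p)$}, Ast\'erisque 330 (2010).

\bibitem[Dou10]{Dou10} G. Dousmanis, \emph{On reductions of families of crystalline Galois representations}, Doc. Math. 15 (2010).

\bibitem[Guz24]{Guz24} A. Guzman, \emph{Reductions of crystalline representations for small weights}, arXiv:2410.01563.

\bibitem[KR09]{KR09} M. Kisin and W. Ren, \emph{Galois representations and Lubin--Tate groups}, Doc. Math. 14 (2009).

\bibitem[LTXZ22]{LTXZ1} R. Liu, N. X. Truong, L. Xiao, and B. Zhao, \emph{A local analogue of the ghost conjecture of Bergdall--Pollack}, arXiv:2206.15372.

\bibitem[LTXZ23]{LTXZ2} R. Liu, N. X. Truong, L. Xiao, and B. Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.

\bibitem[LWX17]{LWX17} R. Liu, D. Wan, and L. Xiao, \emph{The eigencurve over the boundary of weight space}, Duke Math. J. 166 (2017); arXiv:1412.2584.

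\bibitem[Wan26]{Wan26} L. Wang, \emph{The local and global ghost theorems in the non-generic case} (also circulated as \emph{The local ghost theorem in the tr\`es ramifi\'ee case}), arXiv:2609.16714.

\end{thebibliography}

\end{document}
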